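\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sfe}{\mathsf{e}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}

\title{Teleman's Lagrangian and the rigid levels of a moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a compact connected group $G$ acts in a Hamiltonian way on a closed symplectic manifold $M$ which is monotone, or Fano with an arbitrary invariant K\"ahler form. Each point of the spectrum of $QH^*(M)$ determines an element of the Langlands dual group over the Novikov field. These elements make up the central fibre of Teleman's Lagrangian. We prove that the Entov--Polterovich partial quasi-state of the point is supported over a single coadjoint orbit, and that this orbit is the Cartan projection of the dual group element. No freeness or regularity is assumed. In the monotone case only anticanonical orbits of flag varieties occur, and Peterson's stratification says which ones. Every monotone Lagrangian with non-zero complex Floer cohomology meets one of the resulting levels.
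\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected symplectic manifold $(M,\omega)$ on which a compact connected Lie group $G$ acts with moment map $\mu:M\to\fg^*$. We assume that $M$ is \emph{positive} (Definition \ref{d:positive}). This covers monotone manifolds, Fano manifolds with any invariant K\"ahler form, and products of these. Finite covers of $G$ have the same moment map, so we take $G$ to be the product of a simply connected group and a torus.

Let $\Lambda$ be the Novikov field of series $\sum a_jq^{r_j}$ with $a_j\in\C$ and $r_j\to+\infty$ in $\R$, and let $\Lambda_0$ be its valuation ring. We may twist the quantum product by a $B$-field $b\in H^2_G(M;\Lambda_0^\times)$; the case $b=1$ is already of interest. A \emph{point} of $QH^*(M,b)$ is a $\Lambda$-algebra homomorphism $x:QH^{ev}(M,b)\to\Lambda$. Two objects of quite different origin are attached to it.
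\begin{itemize}
\item The idempotent $e_x$ of the local factor at $x$ defines, through spectral invariants, a partial symplectic quasi-state
\[
\zeta_x(H)=\lim_{k\to\infty}c(e_x;kH)/k .
\]
Following \cite{EP}, a compact set $K$ is \emph{heavy} if $\zeta_x(H)\ge\min_KH$ for all $H\in C^\infty(M)$, and \emph{superheavy} if $\zeta_x(H)\le\max_KH$ for all $H$. A superheavy set is heavy, meets every heavy set, and cannot be displaced by a Hamiltonian isotopy.
\item Savelyev's homomorphism $\Phi:H_*(\Omega G)\to QH^*(M,b)$ \cite{Sa} gives a character $x\circ\Phi$ of the Pontryagin ring. The spectrum of that ring is the centralizer $Z$ of a principal nilpotent in the complex Langlands dual group $G^\vee$. So we obtain an element
\[
u(x)\in Z(\Lambda)\subset G^\vee(\Lambda).
\]
\end{itemize}
The map $\Phi$ is the non-equivariant limit of the general Peterson map of Gonz\'alez, Mak and Pomerleano \cite{GMP}. For monotone $M$ they confirmed Teleman's prediction \cite{Te} that $QH^*_G(M)$ is supported on a holomorphic Lagrangian $\mathbb{L}_G(M)$ in the BFM space. The group $Z$ is the fibre of that space over $0\in\Spec H^*(BG)$, and the $u(x)$ are the points of the Lagrangian in this fibre. We ask what they say about the symplectic geometry of $M$.

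For a torus, mirror symmetry suggests an answer. The mirror of $M$ maps to the dual torus, and taking valuations should recover the moment map. For semisimple $G$ the element $u(x)$ is unipotent, so its eigenvalues say nothing. It turns out that one should use its singular values. Fix a maximal torus $T\subset G$ and a closed Weyl chamber $\ft^*_+$. Elements of $\ft^*$ are real cocharacters of $T^\vee$, and the Cartan decomposition \cite{BT} reads
\[
G^\vee(\Lambda)=\bigsqcup_{\xi\in\ft^*_+}G^\vee(\Lambda_0)\,q^{-\xi}\,G^\vee(\Lambda_0).
\]
We write $\xi(u)$ for the label of the double coset of $u$, and put $\xi(x)=\xi(u(x))$. The same set $\ft^*_+$ labels the coadjoint orbits $\cO_\xi\subset\fg^*$. Our main result says that the two labellings match.

\begin{thm}[see Theorem \ref{t:main}]\label{t:intro}
For every point $x$ of $QH^*(M,b)$, the set $\mu^{-1}(\cO_{\xi(x)})$ is non-empty and superheavy for $\zeta_x$. In particular,
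\[
\zeta_x(f\circ\mu)=f\big(\xi(x)\big)
\]
for every $G$-invariant function $f\in C^\infty(\fg^*)$.
\end{thm}

The level may be singular, and the action on it may have positive-dimensional stabilizers. The local factor at $x$ need not be a field. The theorem decides which preimages of invariant sets are heavy. Let $\zeta$ be the partial quasi-state of the unit $1\in QH^*(M,b)$.

\begin{cor}\label{c:sets}
Let $S\subset\fg^*$ be closed and $G$-invariant. Then $\mu^{-1}(S)$ is heavy for $\zeta$ if and only if $S$ contains some $\xi(x)$. It is superheavy for $\zeta$ if and only if $S$ contains every $\xi(x)$.
\end{cor}

Now let $M$ be monotone, normalized so that the equivariant symplectic class is $c_1^G(M)$, and take $b=1$. The points $x$ then correspond to the complex points of $QH^*(M)|_{q=1}$, and setting $q=1$ gives elements $u_0(x)\in Z(\C)$. Peterson showed that $Z$ is the disjoint union of the strata
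\[
Z_L=Z\cap B^\vee_-\,w_Lw_0\,B^\vee_- .
\]
Here $L$ runs over the standard Levi subgroups of $G$, and $w_L$ and $w_0$ are the longest elements of the Weyl groups of $L$ and $G$. Write $2\rho_L$ and $2\rho$ for the sums of their positive roots. The orbit through $2\rho-2\rho_L$ is the flag variety $G/L$ with its anticanonical symplectic form.

\begin{thm}[see \S\ref{s:monotone}]\label{t:monotone}
If $u_0(x)\in Z_L$, then $\xi(x)=2\rho-2\rho_L$. Hence the moment image of every monotone Hamiltonian $G$-manifold contains an anticanonical orbit, and
\[
\bigcup_L\mu^{-1}(\cO_{2\rho-2\rho_L})
\]
is superheavy for $\zeta$.
\end{thm}

This finite list of orbits depends only on $G$. For a torus it consists of the origin, and we recover the special fibre of Entov and Polterovich \cite{EP}.

\begin{cor}\label{c:lag}
In the monotone case, let $N\subset M$ be a closed monotone spin Lagrangian, with a rank one complex local system for which $HF^*(N,N)\ne0$. Then $N$ meets $\mu^{-1}(\cO_{\xi(x)})$ for every $x$ such that $e_x$ has non-zero image under the closed--open map. In particular, $\mu(N)$ meets an anticanonical orbit.
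\end{cor}

The Lagrangian $N$ is not assumed to have any symmetry. If $\mu(N)$ lies in one coadjoint orbit, that orbit must be $\cO_{\xi(x)}$. This is the non-abelian form of the principle that the valuation of the mirror map is the moment map.

We state the limits of these results. Positivity is used to keep all moduli spaces within reach of classical transversality, and we do not prove the theorem for arbitrary closed symplectic manifolds. We also do not treat bulk deformations of degree greater than two, or the points of $\mathbb{L}_G(M)$ at which the equivariant parameters are non-zero.

\subsection{Related constructions}

The abelian case goes back to \cite{EP}. For toric manifolds, superheavy fibres are located by valuations in \cite{Bo,FOOO1}. The mirror map of a Hamiltonian action is studied through invariant Lagrangians in \cite{LLL,CL}. Non-displaceable fibres for particular non-abelian actions have been found from disc potentials, see \cite{CKO,Xi}.

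Our proof uses several existing ideas. The family of Floer complexes parametrized by $G$ is central to the work of Pomerleano and Teleman \cite{PT}, who relate its equivariant homology to a smooth quotient $M/\!/G$. Koszul complexes for $H_*(\Omega G)$ are used by Evans and Lekili \cite{EL} when $\mu^{-1}(0)$ is a Lagrangian orbit. Testing a Hamiltonian $G$-manifold against flag varieties is Teleman's proposal \cite{Te}, and it rests on the theorem of Peterson, Lam--Shimozono and Chow recalled below. Equation \eqref{e:ode}, in which the moment map of a Floer cylinder drives the group parameter, is modelled on the vortex equations \cite{CGS} and on Rabinowitz Floer homology. The use of a slow homotopy also comes from the latter \cite{CF}. We impose the coupling only on a compact part of the cylinder. For this reason we never need the reduced space to be smooth.

\subsection{Organization of the paper}

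Section \ref{s:background} collects facts about spectral invariants and the dual group, and shows that each regular element of $Z(\Lambda)$ comes from a flag manifold. Section \ref{s:family} studies Floer homology over $G$ and contains the main estimate. Theorem \ref{t:intro} and Corollary \ref{c:sets} are proved in Section \ref{s:proof}. Section \ref{s:monotone} treats the monotone case and gives examples.

\section{Background}\label{s:background}

\subsection{Spectral invariants}

Our conventions are $S^1=\R/\Z$ and $\omega(X_H,\cdot)=-dH$. An element $\eta\in\fg$ acts by the Hamiltonian vector field $X_\eta$ of $\langle\mu,\eta\rangle$. We identify $\fg$ with $\fg^*$ by an invariant inner product. For $f\in\Lambda$ let $\nu(f)$ be minus the valuation, so $\nu(q^{-r})=r$. For a vector or a matrix, $\nu$ is the maximum over the entries. Recall that $\Lambda$ is complete and algebraically closed.

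\begin{defn}\label{d:positive}
A closed connected Hamiltonian $G$-manifold $X$ is \emph{positive} if it has an invariant compatible almost complex structure $J_0$ which is tamed by a closed two-form representing $c_1(X)$.
\end{defn}

We only use compatible almost complex structures in a small, contractible, $G$-invariant $C^0$-ball around $J_0$. For all of them, every non-constant holomorphic sphere has positive Chern number. Bubbling therefore lowers the index by at least two, also in families. Generic choices then suffice for all moduli spaces below, as in the monotone case \cite{HS,MS}.

Let $r$ be the rank of $G$. Besides $\Lambda$ we use the coefficient rings
\[
\widehat R=\Lambda[[y_1,\dots,y_r]],\qquad R_k=\widehat R/\fm^k,\qquad \fm=(y_1,\dots,y_r).
\]
For such a ring $R$, let $R^\circ$ be the subring of elements with coefficients in $\Lambda_0$. A $B$-field is then a class $b\in H^2_G(X;(R^\circ)^\times)$. On $R_k$ we define $\nu$ using the monomial basis.

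For a non-degenerate Hamiltonian $H$, the complex $CF(H)$ is the free module on the contractible one-periodic orbits. A cylinder $v$ is counted with weight $q^{\int v^*\omega}$, times the holonomy of the local system on the loop space transgressed from $b$. The homology is $QH^*(X,b)$. Over $\Lambda$ or $R_k$, the \emph{level} of a chain $\sum f_\gamma\gamma$ is
\[
\max_\gamma\Big(\nu(f_\gamma)+\int_0^1H_t(\gamma(t))\,dt\Big).
\]
The number $c(a;H)$ is the infimum of the levels of cycles representing $a$. It extends to all $H$ by continuity and is unchanged by reparametrizing time. We use the following standard properties \cite{EP,FOOO1,Us}, the second and third only over $\Lambda$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $c(a;0)=\nu(a)$ and $c(a;H)-c(a;H')\le\int_0^1\max(H_t-H'_t)\,dt$.
\item\label{S2} $c(aa';H+H')\le c(a;H)+c(a';H')$ for Poisson commuting autonomous $H,H'$.
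\item\label{S3} $c(a;H)=\sup_{a'\ne0}\big(\nu(\langle a,a'\rangle)-c(a';-H)\big)$ for autonomous $H$, where $\langle\,,\rangle$ is the Poincar\'e pairing.
\item\label{S4} If $H$ is pulled back from $X$ to $X\times X'$, then $c(a\otimes1;H)\le c(a;H)$.
\end{enumerate}
Property \ref{S4} follows by taking tensor products of cycles. It remains valid when the $B$-field on $X'$ has coefficients in $R_k$.

\subsection{$H_*(\Omega G)$ and the dual group}

Choose maps $f_j:S^{d_j}\to G$, $1\le j\le r$, as follows. Those with $d_j=1$ form a basis of $\pi_1$ of the torus factor. The others form a basis of the rational homotopy of the simply connected factor, and have $d_j$ odd. If $d_j=1$, let $\sigma_j\in H_0(\Omega G)$ be the class of the loop and put $s_j=\sigma_j-1$. If $d_j>1$, let $s_j\in H_{d_j-1}(\Omega G)$ be the class of the adjoint sphere. By the Milnor--Moore theorem, $H_*(\Omega G;\C)$ is the polynomial ring in $s_1,\dots,s_r$ with the $\sigma_j$ inverted.

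A loop in $G$ gives, by clutching, a bundle over $S^2$ with fibre $X$. A section has a class $A\in H_2^G(X;\Z)$, and an area obtained by pairing $A$ with the equivariant symplectic class. We orient $S^2$ so that, for a cocharacter $\lambda$, the constant section through a fixed point $p$ has area $-\langle\mu(p),\lambda\rangle$. Count holomorphic sections over a cycle of loops with weights $q^{\area(A)}b(A)$, and evaluate them at a point of $S^2$. This defines the ring homomorphism
\[
\Phi:H_*(\Omega G;\C)\to QH^{ev}(X,b)
\]
of Seidel and Savelyev \cite{Se,Sa}. For the diagonal action on a product it is given by the coproduct of $H_*(\Omega G)$. Thus
\begin{equation}\label{e:kunneth}
\Phi(\sigma_j)=\Phi(\sigma_j)\otimes\Phi(\sigma_j),\qquad
\Phi(s_j)=\Phi(s_j)\otimes1+1\otimes\Phi(s_j)\quad(d_j>1).
\end{equation}

Let $B^\vee,B^\vee_-\subset G^\vee$ be the standard opposite Borel subgroups. For a dominant cocharacter $\lambda$ of $G$, let $V_\lambda$ be the irreducible representation of $G^\vee$ with highest weight $\lambda$. Let $\Delta_\lambda(u)$ be the coefficient of the highest weight vector in $u$ applied to the lowest weight vector.

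\begin{thm}[Ginzburg \cite{Gi}, Yun--Zhu \cite{YZ}]\label{t:ginzburg}
There is a principal nilpotent $\sfe\in\fg^\vee$, a sum of non-zero vectors in the simple root spaces, whose centralizer $Z$ satisfies $\C[Z]\cong H_*(\Omega G;\C)$ as Hopf algebras. The group $H_{2d}(\Omega G;\C)$ consists of the functions of weight $d$ for conjugation by the cocharacter $\rho$.
\end{thm}

Let $F=G/T$, realized as the orbit $\cO_\eta$ of a regular $\eta\in\ft^*_+$. It is a Fano K\"ahler manifold, and its complex structure does not depend on $\eta$. For a cocharacter $\lambda$, let $A_\lambda$ be the class of the constant section through the point $\eta$. The map $\lambda\mapsto A_\lambda$ identifies the cocharacter lattice with $H_2^G(F;\Z)$, and $\area(A_\lambda)=-\langle\eta,\lambda\rangle$. Let $\mathcal{Q}=\C[H_2^G(F;\Z)]$, with basis $Q^A$. Write $QH_{\mathcal Q}(F)$ for quantum cohomology with the class $A$ weighted by $Q^A$.

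\begin{thm}[Peterson, Lam--Shimozono \cite{LS}, Chow \cite{Ch1,Ch2}]\label{t:peterson}
The map $\Phi$ extends to an isomorphism
\[
\C[Z]\big[\Delta_\lambda^{-1}:\lambda\text{ dominant}\big]\cong QH_{\mathcal Q}(F),
\]
and $\Phi(\Delta_\lambda)\in\C^\times Q^{A_\lambda}$.
\end{thm}

For simple $G$, this is the non-equivariant Borel case of \cite[Theorem B]{Ch2}, together with the identification of $\Phi$ with Peterson's map in \cite[Theorem 4.9]{Ch1}. The general case follows by taking products, since the statement is trivial for a torus. To compare conventions, note that $A_\lambda$ is the class of the constant section of least area in the bundle clutched by $\lambda$.

\subsection{The Cartan projection on $Z$}

The Cartan projection of $u\in G^\vee(\Lambda)$ is determined by
\begin{equation}\label{e:cartan}
\nu\big(u|_{V_\lambda}\big)=\langle\xi(u),\lambda\rangle\qquad(\lambda\text{ dominant}).
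\end{equation}
We have $\cO_{\xi(u^{-1})}=-\cO_{\xi(u)}$. Call $u$ \emph{regular} if $\xi(u)$ lies in the open chamber.

\begin{lem}\label{l:cartan}
Let $u\in Z(\Lambda)$, let $\xi=\xi(u)$, and let $L\subset G$ be the stabilizer of $\xi$.
\begin{enumerate}[label=(\alph*)]
\item If $u$ is regular, then $\nu(\Delta_\lambda(u))=\langle\xi,\lambda\rangle$ for all dominant $\lambda$.
\item For all small $\epsilon>0$, the element $u\exp(q^{-\epsilon}\sfe)$ is regular, with Cartan projection $\xi+2\epsilon\rho_L$.
\end{enumerate}
\end{lem}

\begin{proof}
A principal nilpotent lies in a unique Borel subalgebra. Hence it lies in a unique parabolic subalgebra of each conjugacy class. It follows that if $W$ is a $B^\vee$-stable subspace of a representation, and a translate $kW$ is $\sfe$-stable, then $kW=W$.

Write $u=k_1q^{-\xi}k_2$ with $k_i\in G^\vee(\Lambda_0)$, and use bars for reduction to $\C$. Let $W\subset V_\lambda$ be the sum of the weight spaces on which $\xi$ is maximal, and let $\pi$ be the projection onto it. The operator $q^{\langle\xi,\lambda\rangle}u$ on $V_\lambda$ reduces to $\bar u=\bar k_1\pi\bar k_2$, which commutes with $\sfe$. Its image $\bar k_1W$ is $\sfe$-stable, so it equals $W$.

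(a) Here $W$ is the highest weight line. The image of the transpose of $\bar u$ is an $\sfe$-stable translate of the highest weight line of $V_\lambda^*$, so it is that line. Therefore $\bar u$ takes the lowest weight vector to a non-zero highest weight vector. This is the claim.

(b) The space $W$ is the irreducible representation of $L^\vee$ with highest weight $\lambda$. The element $\sfe$ acts on it as a principal nilpotent of $L^\vee$. So $\sfe^j\bar u\ne0$ exactly when $j\le m:=\langle2\rho_L,\lambda\rangle$. In other words, $\nu(\sfe^ju)$ equals $\langle\xi,\lambda\rangle$ for $j\le m$, and is smaller for $j>m$. For small $\epsilon$, the term $j=m$ thus strictly dominates the finite sum $\sum_jq^{-j\epsilon}\sfe^ju/j!$. This gives
\[
\nu\big(u\exp(q^{-\epsilon}\sfe)|_{V_\lambda}\big)=\langle\xi+2\epsilon\rho_L,\lambda\rangle .
\]
Apply this to finitely many $\lambda$ which span $\ft$, and use \eqref{e:cartan}. The vector $\xi+2\epsilon\rho_L$ pairs to $2\epsilon$ with the simple coroots of $L$. For small $\epsilon$ it pairs positively with the other simple coroots too.
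\end{proof}

\begin{cor}\label{c:flag}
Let $u\in Z(\Lambda)$ be regular and let $F=\cO_{\xi(u)}$. There are a $B$-field $b$ on $F$ and a point $x$ of $QH^*(F,b)$ with $u(x)=u$. Moreover, there is a deformation $\widehat b$ of $b$ over $\widehat R$ such that
\[
QH^*(F,\widehat b)\cong\prod_z\widehat{\cO}_{Z,z}
\]
as algebras over $\Lambda[Z]$. The product is over a finite subset of $Z(\Lambda)$ containing $u$, and $\widehat{\cO}_{Z,z}$ is the completed local ring of $\Lambda[Z]$ at $z$.
\end{cor}

\begin{proof}
By Lemma \ref{l:cartan}(a), no $\Delta_\lambda$ vanishes at $u$. So $u$ defines a character $QH_{\mathcal Q}(F)\to\Lambda$ by Theorem \ref{t:peterson}. By the same lemma, it sends $Q^{A_\lambda}$ to an element of valuation $-\langle\xi(u),\lambda\rangle=\area(A_\lambda)$. Its restriction to $\mathcal Q$ is therefore $Q^A\mapsto q^{\area(A)}b(A)$, with $b$ valued in $\Lambda_0^\times$. This gives $b$ and $x$.

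Put $\widehat b=b\exp(\sum y_i\theta_i)$, where the $\theta_i$ are a basis of $H^2_G(F;\Z)$. This identifies $\widehat R$ with the completion of $\mathcal Q\otimes\Lambda$ at the character just described. The ring $QH_{\mathcal Q}(F)$ is finite over $\mathcal Q$. Its base change to $\widehat R$ is hence the product of its completed local rings at the points of the fibre.
\end{proof}

\section{Floer homology over the group}\label{s:family}

In this section $X$ is any positive Hamiltonian $G$-manifold with a $B$-field, and $\mu$ is its moment map.

\subsection{Overview of the construction}

Each $g\in G$ is a symplectomorphism of $X$ and has a Floer complex. These complexes assemble into a group $HF(G)$, which receives a map
\[
\iota:QH^*(X,b)\to HF(G)
\]
from the fibre at the identity. We prove two things about $\iota$.
\begin{itemize}
\item If the $\Phi(s_j)$ form a regular sequence, then $\iota$ is the quotient by the ideal that they generate (Proposition \ref{p:koszul}).
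\item If $\iota(a)\ne0$, then $c(a;H)$ is bounded below, uniformly over all $H$ which vanish near $\mu^{-1}(0)$ (Proposition \ref{p:estimate}).
\end{itemize}
The reason for the second statement is that the derivative of the action in the direction of $G$ is the moment map. When a Floer cylinder is away from $\mu^{-1}(0)$, we can lower its action by moving $g$. If $H$ is switched off slowly, this gain pays for the whole homotopy.

In Section \ref{s:proof} we apply both statements to the product of $M$ with two flag manifolds, chosen so as to cancel $u(x)$.

\subsection{The family complex}

Fix a function $\alpha(t)\ge0$ with support in $(0,\frac12)$ and integral $1$. Fix a non-decreasing function $\beta(t)$ which is $0$ on $[0,\frac12]$ and $1$ near $t=1$. All time-dependent Hamiltonians in this section are supported in $0<t<\frac12$.

Consider pairs consisting of a path $g:\R\to G$ and a map $v:\R\times[0,1]\to X$ with $v(s,1)=g(s)v(s,0)$. Put
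\[
\eta=\dot gg^{-1},\qquad D_sv=\partial_sv-\beta(t)X_{\eta}(v),\qquad
\bar\mu(s)=\int_0^1\beta'(t)\,\mu(v(s,t))\,dt .
\]
Such a pair is a cylinder in the bundle over $G\times S^1$ formed by the mapping tori of the elements of $G$. The closed form $\omega-d(\beta\langle\mu,dg\,g^{-1}\rangle)$ descends to this bundle and represents the equivariant symplectic class. Its integral over the cylinder is
\[
\area(v)=\int v^*\omega+\int_\R\langle\mu(v(s,1)),\eta\rangle\,ds .
\]
The bundle has structure group $G$, so $b$ also pulls back to it. We weight a cylinder by $q^{\area(v)}$ and the holonomy of $b$. The Floer equation is
\begin{equation}\label{e:floer}
D_sv+J\big(\partial_tv-X_{H_{s,t}}(v)\big)=0,
\end{equation}
where $J$ may depend on $(s,t,g)$ and matches under $g$ at $t=0,1$.

\begin{lem}\label{l:area}
Let $v$ solve \eqref{e:floer} and converge to orbits $\gamma_\pm$ of Hamiltonians $H^\pm$ as $s\to\pm\infty$. Suppose that $g$ has finite length. Then
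\[
\area(v)=\int_0^1H^+_t(\gamma_+)\,dt-\int_0^1H^-_t(\gamma_-)\,dt+\int_\R E(s)\,ds,
\]
where
\[
E(s)=\|D_sv\|^2_{L^2[0,1]}+\langle\bar\mu,\eta\rangle-\int_0^1(\partial_sH_{s,t})(v)\,dt .
\]
\end{lem}

\begin{proof}
We have $\omega(\partial_sv,\partial_tv)=\omega(D_sv,\partial_tv)-\beta\,\partial_t\langle\mu(v),\eta\rangle$. Integrating by parts in $t$ gives
\[
\int_0^1\omega(\partial_sv,\partial_tv)\,dt+\langle\mu(v(s,1)),\eta\rangle
=\int_0^1\omega(D_sv,\partial_tv)\,dt+\langle\bar\mu,\eta\rangle .
\]
By \eqref{e:floer}, $\omega(D_sv,\partial_tv)=|D_sv|^2+dH(D_sv)$. On the support of $H$ we have $\beta=0$, so $dH(D_sv)=\partial_s(H(v))-(\partial_sH)(v)$. Now integrate in $s$.
\end{proof}

Let $f:B\to G$ be a smooth map from a closed manifold. We recall its family Floer complex, in the form described by Hutchings \cite{Hu}; compare \cite{PT}. Choose a Morse--Smale negative gradient field on $B$. Choose generic Hamiltonians $K_y$ and almost complex structures depending on $y\in B$.

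The complex $CF(B)$ is the finite free module generated by pairs $(y,\gamma)$. Here $y$ is a critical point, and $\gamma$ is a trajectory of $K_y$ with $\gamma(1)=f(y)\gamma(0)$. The differential counts gradient lines $y(s)$ together with solutions of \eqref{e:floer} for $g=f(y(s))$ and $H_s=K_{y(s)}$. Gradient lines have uniformly bounded length. So Lemma \ref{l:area} bounds the energy in terms of the area, and the counts converge.

Denote the homology by $HF(B)$. Filtering by the Morse index gives a spectral sequence with
\[
E^2=H_*\big(B;QH^*(X,b)\big),
\]
where the local coefficient system is pulled back from $G$. A map $B'\to B$ over $G$ induces a filtered chain map, defined using a half gradient line in $B'$ followed by one in $B$. On $E^2$ it is the usual push-forward.

For $B=G$ and $f=\mathrm{id}$ we fix these choices once and for all. We take $1$ to be the minimum of the Morse function, and write $V:G\to\fg$ for the negative gradient field in the right trivialization. The map $\iota$ is induced by the inclusion of the fibre over $1$.

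\begin{prop}\label{p:koszul}
Write $\mathsf{Q}=QH^*(X,b)$, and let $H_*(\Omega G)$ act on it through $\Phi$. Suppose that, for each $j$, the element $s_j$ acts injectively on $\mathsf Q/(s_1,\dots,s_{j-1})\mathsf Q$. Then $\iota$ induces an isomorphism
\[
\mathsf Q/(s_1,\dots,s_r)\mathsf Q\cong HF(G).
\]
\end{prop}

\begin{proof}
Let $B_j=S^{d_1}\times\dots\times S^{d_j}$, mapped to $G$ by the pointwise product of $f_1,\dots,f_j$. The map $B_r\to G$ is the product of a homotopy equivalence of tori and a rational homology equivalence of simply connected manifolds. It induces an isomorphism on $E^2$. So $HF(B_r)\cong HF(G)$, compatibly with the inclusions of the fibre.

Give each sphere a Morse function with two critical points, and arrange that $f_j$ sends both to $1$. For a circle, arrange also that $f_j$ is constant on one of the two arcs. Then $CF(S^{d_j})$ is the cone of an endomorphism of the complex of the fibre. This endomorphism counts continuation cylinders over the family of gradient lines from the maximum to the minimum.

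That family is a cycle in $\Omega G$. It represents $\pm s_j$ if $d_j>1$, and $\pm(\sigma_j^{\pm1}-1)$ if $d_j=1$. Gluing the Piunikhin--Salamon--Schwarz caps to both ends turns the count into the two-pointed count of sections over this cycle. As for a single loop \cite{Se,MS,Sa}, this is quantum multiplication by the image of the cycle under $\Phi$. Up to a unit, the endomorphism therefore acts on $\mathsf Q$ as $s_j$.

We show by induction that the inclusion of the fibre gives $\mathsf Q/(s_1,\dots,s_j)\mathsf Q\cong HF(B_j)$. The case $j=0$ is trivial. With the product Morse function, $CF(B_j)$ is the cone of an endomorphism $\partial_j$ of $CF(B_{j-1})$. It contains $CF(S^{d_j})$ as the subcomplex lying over the minimum of $B_{j-1}$. Hence $\partial_j$ acts as a unit times $s_j$ on the image of $\mathsf Q$ in $HF(B_{j-1})$. By induction this image is everything. The hypothesis says that $\partial_j$ is injective on homology, so $HF(B_j)$ is its cokernel.
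\end{proof}

\subsection{The coupled continuation map}

Let the coefficient ring now be $\Lambda$ or $R_k$. Define $\nu$ on $CF(G)$ using its basis of generators, and on $HF(G)$ as the infimum over representatives. Subspaces of a finite-dimensional space over $\Lambda$ are closed, so $\exp\nu$ is a norm on $HF(G)$.

\begin{prop}\label{p:estimate}
There is a constant $C$ such that
\[
c(a;H)\ge\nu(\iota a)-C
\]
for all $a\in QH^*(X,b)$ and all $H\in C^\infty(X)$ which vanish on some neighbourhood of $\mu^{-1}(0)$.
\end{prop}

\begin{proof}
\emph{Step 1: a gap.} We claim that there is $\delta>0$, depending on $H$, with the following property. If $\kappa\in[0,1]$ and a path $\gamma:[0,1]\to X$ satisfies
\begin{equation}\label{e:gap}
\|\dot\gamma-\kappa\alpha X_H(\gamma)\|_{L^2}^2+\Big|\int_0^1\beta'\mu(\gamma)\,dt\Big|^2<\delta,
\end{equation}
then $H$ vanishes along $\gamma$. The metrics defined by our almost complex structures are uniformly equivalent, so it does not matter which is used.

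Choose $d>0$ such that $H=0$ on $U=\{|\mu|<d\}$. On $[\frac12,1]$ we have $\alpha=0$, so this part of $\gamma$ has length $O(\sqrt\delta)$. Since $\beta'$ is a probability density on $[\frac12,1]$, it follows that $|\mu(\gamma(t))|=O(\sqrt\delta)$ there. Now follow $\gamma$ backwards from $t=\frac12$. As long as it stays in $U$ we have $X_H=0$, so it travels a distance $O(\sqrt\delta)$. For small $\delta$ it never leaves $U$. This proves the claim. Fix a length $\ell\ge1$ with $\ell\ge2\max|H|/\delta$.

\smallskip
\emph{Step 2: the equations.} Let $H^-$ be a non-degenerate Hamiltonian with $|H^--\alpha H|\le1$. Choose smooth functions $\chi,\psi,\kappa:\R\to[0,1]$ such that:
\begin{itemize}
\item $\chi$ is supported in $(0,\ell+2)$ and equals $1$ on $[1,\ell+1]$;
\item $\psi$ increases from $0$ to $1$ on $[\ell+1,\ell+2]$ and is constant on either side;
\item $\kappa$ decreases from $1$ to $0$ on $[1,\ell+1]$, is constant on either side, and has $|\kappa'|\le2/\ell$.
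\end{itemize}
Let $H_s=H^-$ for $s\le0$. On $[0,1]$, let $H_s$ move monotonically along the segment from $H^-$ to $\alpha H$. For $s\ge1$ put
\[
H_s=\kappa(s)\,\alpha H+\psi(s)K_{g(s)} .
\]
We consider pairs $(g,v)$ which solve \eqref{e:floer} together with
\begin{equation}\label{e:ode}
\dot gg^{-1}=\chi(s)\,\bar\mu(s)+\psi(s)V(g),\qquad g(0)=1 .
\end{equation}
For $s\le0$ these are the equations defining $CF(H^-)$. For $s\ge\ell+2$ they are the equations defining $CF(G)$.

\smallskip
\emph{Step 3: the chain map.} The term $\chi\bar\mu$ is of order zero and has compact support in $s$. It changes the linearized operator by a compact one. It is also bounded, so $|\dot g|$ is bounded a priori. Thus Fredholm theory, gluing and Gromov--Floer compactness are those of the parametrized Floer equation; compare \cite{BO}. Lemma \ref{l:area} supplies the energy bound in terms of the area.

For transversality, we perturb $H_s$ slightly for $0<s<1$. We also add to the right side of \eqref{e:ode} a small term depending on $(s,g)$ and supported in $0\le s\le\ell+2$. These perturbations suffice. Indeed, take an element of the cokernel of the universal linearized operator. The second perturbation forces its $\fg$-component to vanish on $[0,\ell+2]$, which contains the support of $\chi$. Its other component then solves the ordinary adjoint Cauchy--Riemann equation. That component vanishes by the first perturbation and unique continuation. The $\fg$-component now solves a homogeneous linear differential equation, so it vanishes as well.

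By positivity, no sphere bubbles appear in the moduli spaces of dimension zero and one. Counting isolated solutions therefore defines a chain map
\[
\Psi:CF(H^-)\to CF(G).
\]
Scaling $\chi$ and the added term down to zero gives a chain homotopy. At the end of it, \eqref{e:ode} forces $g\equiv1$, because $V(1)=0$. So $\Psi$ is homotopic to an ordinary continuation map followed by the inclusion of the fibre. In other words, $\Psi$ induces $\iota$.

\smallskip
\emph{Step 4: the estimate.} We bound $\int E(s)\,ds$ from below for any solution. We take the perturbations of Step 3 so small that their contribution to this integral is at most $1$ in absolute value, and omit them from the notation.

On $(-\infty,1]$ we have $\langle\bar\mu,\eta\rangle=\chi|\bar\mu|^2\ge0$. The term $\partial_sH_s$ contributes at most $1$ in absolute value. So the integral over this range is at least $-1$.

On $[1,\ell+1]$ we have $\eta=\bar\mu$, and by \eqref{e:floer}
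\[
E(s)=\|\partial_tv-\kappa\alpha X_H\|^2_{L^2}+|\bar\mu|^2-\kappa'(s)\int_0^1\alpha H(v)\,dt .
\]
If the sum of the first two terms is less than $\delta$, the last term vanishes by Step 1. Otherwise we use that the last term has absolute value at most $2\max|H|/\ell\le\delta$. In both cases $E(s)\ge0$.

On $[\ell+1,\infty)$, the length of $g$ is at most $\max|\mu|+\max|V|+1$ plus the maximal length of a gradient line of $V$. This bounds the integrals of $|\langle\bar\mu,\eta\rangle|$ and of $|\partial_sH_s|$ in terms of the fixed data on $G$.

The term $\int H^+_t(\gamma_+)\,dt$ is also bounded in terms of the fixed data. By Lemma \ref{l:area}, there is a constant $C_0$, independent of $H$, with
\[
-\area(v)\le\int_0^1H^-_t(\gamma_-)\,dt+C_0 .
\]
So $\nu(\Psi z)$ is at most the level of $z$ plus $C_0$, for every chain $z$. Taking the infimum over cycles representing $a$, and using \ref{S1}, we get
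\[
\nu(\iota a)\le c(a;H^-)+C_0\le c(a;H)+C_0+1 .\qedhere
\]
\end{proof}

\section{The superheavy level}\label{s:proof}

\subsection{Cancelling $u(x)$}

Fix a point $x$ of $QH^*(M,b)$. Put $u=u(x)$ and $\xi=\xi(x)$, and let $L$ be the stabilizer of $\xi$. For small $\epsilon>0$ set
\[
u_2=\exp(q^{-\epsilon}\sfe),\qquad u_1=(uu_2)^{-1}.
\]
Apply Lemma \ref{l:cartan}(b) to $u$ and to $1$. It shows that $u_1$ and $u_2$ are regular, and that the corresponding orbits are
\[
F_1=-\cO_{\xi+2\epsilon\rho_L},\qquad F_2=\cO_{2\epsilon\rho}.
\]
Let $X=M\times F_1\times F_2$ with the diagonal action. It is positive.

\begin{lem}\label{l:inject}
For some $k$ there is a $B$-field on $F_1\times F_2$ over $R_k$ such that
\[
e_xQH^*(M,b)\to HF(G),\qquad a\mapsto\iota(a\otimes1\otimes1)
\]
is injective. Here $HF(G)$ is formed for $X$.
\end{lem}

\begin{proof}
We first work over $\widehat R$. By Corollary \ref{c:flag}, choose a $B$-field $b_2$ on $F_2$ and a point $x_2$ with $u(x_2)=u_2$. On $F_1$, take the deformed $B$-field $\widehat b_1$ attached to $u_1$. Then $\mathsf Q=QH^*(X)$ is a finite direct sum of modules
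\[
P\otimes_\Lambda\widehat{\cO}_{Z,z}=P[[t_1,\dots,t_r]],\qquad t_j=s_j-s_j(z),
\]
where $P=e_{x'}QH^*(M\times F_2)$ is the summand of a point $x'$.

By \eqref{e:kunneth}, $s_j$ acts on such a module as a unit times $t_j+c_j+n_j$. Here $c_j\in\Lambda$, and the $n_j$ are commuting nilpotent endomorphisms of $P$. All the $c_j$ vanish exactly when $u(x')z=1$. If $c_j\ne0$, the operator $t_j+c_j+n_j$ is invertible. If $c_j=0$, it is injective, and passing to its cokernel eliminates the variable $t_j$.

So the hypothesis of Proposition \ref{p:koszul} holds. The group $HF(G)$ is the direct sum of the spaces $P$ over the pairs $(x',z)$ with $u(x')z=1$. One such pair is $x'=(x,x_2)$, $z=u_1$. The component of $\iota(a\otimes1\otimes1)$ there is $a\otimes e_{x_2}$. This proves injectivity over $\widehat R$.

Finally, $CF(G)$ is a finite free complex over $\widehat R$, and its homology has finite length. By the Artin--Rees lemma there is $k_0$ such that every cycle in $\fm^kCF(G)$ lies in $\fm^{k-k_0}$ times the module of cycles. For large $k$, such a cycle is a boundary. Hence reduction modulo $\fm^k$ is injective on $HF(G)$.
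\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{t:main}
The set $K=\mu^{-1}(\cO_{\xi(x)})$ is non-empty, and
\[
\min_KH\le\zeta_x(H)\le\max_KH\qquad\text{for all }H\in C^\infty(M).
\]
\end{thm}

\begin{proof}
Let $K_\epsilon\subset M$ be the projection of the zero level of the moment map of $X$. At a point of $K_\epsilon$, the value of $\mu$ lies in $\cO_{\xi+2\epsilon\rho_L}-\cO_{2\epsilon\rho}$, so its distance to $\cO_\xi$ is $O(\epsilon)$. By compactness, any given open set containing $K$ contains $K_\epsilon$ for small $\epsilon$.

Fix $\epsilon$, and let $H\in C^\infty(M)$ vanish near $K_\epsilon$. Its pull-back to $X$ vanishes near the zero level. For $a\in e_xQH^*(M,b)$, property \ref{S4} and Proposition \ref{p:estimate} give
\[
c(a;-H)\ge c(a\otimes1\otimes1;-H)\ge\nu\big(\iota(a\otimes1\otimes1)\big)-C .
\]
Any two norms on a finite-dimensional space over $\Lambda$ are equivalent. So by Lemma \ref{l:inject} there is $C_1$, independent of $H$, with
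\begin{equation}\label{e:lower}
c(a;-H)\ge\nu(a)-C_1\qquad\text{for all }a\in e_xQH^*(M,b).
\end{equation}

Let $a'\in QH^*(M,b)$ satisfy $\langle e_x,a'\rangle\ne0$. Since $\langle e_x,a'\rangle=\langle1,e_xa'\rangle$, inequality \eqref{e:lower} and \ref{S2} give
\[
\nu(\langle e_x,a'\rangle)\le\nu(e_xa')\le c(e_xa';-H)+C_1\le c(a';-H)+\nu(e_x)+C_1 .
\]
By \ref{S3}, $c(e_x;H)\le\nu(e_x)+C_1$. The same bound holds for all multiples of $H$. Therefore
\begin{equation}\label{e:vanish}
\zeta_x(H)\le0\qquad\text{whenever $H$ vanishes near }K_\epsilon .
\end{equation}
Letting $\epsilon\to0$, we see that $\zeta_x(H)\le0$ whenever $H$ vanishes near $K$. If $K$ were empty this would apply to $H=1$, whereas $\zeta_x(1)=1$. So $K$ is non-empty.

For arbitrary $H$ and $d>0$, there is a function $H'$ vanishing near $K$ with $H\le\max_KH+d+H'$. By \ref{S1}, $\zeta_x(H)\le\max_KH+d$. This proves the upper bound. The lower bound follows from it, because $\zeta_x(H)+\zeta_x(-H)\ge0$ by \ref{S2}.
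\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sets}]
Since $1=\sum e_x$, we have $c(1;H)\le\max_xc(e_x;H)$. By \ref{S2}, $c(e_x;H)\le c(1;H)+\nu(e_x)$. Hence $\zeta=\max_x\zeta_x$, and both ``if'' statements follow from Theorem \ref{t:main}.

Suppose that $S$ contains no $\xi(x)$. Take an invariant function $f$ which is $1$ on $S$ and $0$ at every $\xi(x)$. Then $\zeta(f\circ\mu)=0$, so $\mu^{-1}(S)$ is not heavy. Suppose next that $S$ omits some $\xi(x)$. Take $f$ to be $0$ on $S$ and $1$ at that point. Then $\zeta(f\circ\mu)\ge1$, so $\mu^{-1}(S)$ is not superheavy.
\end{proof}

\section{The monotone case}\label{s:monotone}

From now on the equivariant symplectic class is $c_1^G(M)$, and $b=1$ unless stated otherwise. The area of a section is then its vertical Chern number. We include the short proof of Peterson's description of the strata.

\begin{lem}[Peterson]\label{l:strata}
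If $Z$ meets $B^\vee_-wB^\vee_-$, then $w=w_Lw_0$ for a standard Levi subgroup $L$.
\end{lem}

\begin{proof}
Suppose that $b_1\dot wb_2$ centralizes $\sfe$, with $b_i\in B^\vee_-$. Then $\Ad(\dot w)\Ad(b_2)\sfe=\Ad(b_1^{-1})\sfe$. For $b'\in B^\vee_-$, the element $\Ad(b')\sfe$ has a non-zero component in each simple root space, and none in the other positive root spaces. So $w$ sends each simple root to a simple root or a negative root. Equivalently, $w'=ww_0$ sends each simple root to a positive root or the negative of a simple root.

Let $I$ be the set of simple roots made negative by $w'$, and let $L$ be the corresponding Levi subgroup. Then $w'w_L$ sends $I$ to simple roots. If $\gamma\notin I$ is simple, then $w'w_L\gamma$ is congruent to $w'\gamma$ modulo the span of the simple roots $-w'I$. The root $w'\gamma$ is positive and lies outside that span. So $w'w_L\gamma$ is positive. Thus $w'w_L$ sends all simple roots to positive roots, and $w'=w_L$.
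\end{proof}

\begin{proof}[Proof of Theorem \ref{t:monotone}]
The quantum product is graded, with $\deg q=2$. So each point $x$ comes from a complex point $x_0$ of $QH^*(M)|_{q=1}$, by the rule $x(a)=q^jx_0(a)$ for $a\in H^{2j}(M;\C)$. The dimension formula for sections shows that $\Phi$ maps $H_{2d}(\Omega G)$ to degree $-2d$. Hence $x\circ\Phi=q^{-d}\,x_0\circ\Phi$ on this group. By Theorem \ref{t:ginzburg},
\[
u(x)=q^{-\rho}\,u_0(x)\,q^{\rho}.
\]
Write $u_0(x)=b_1\dot wb_2$ with $b_i\in B^\vee_-(\C)$ and $w=w_Lw_0$. Conjugation by $q^{-\rho}$ scales the negative root groups by positive powers of $q$. So it carries $b_1$ and $b_2$ into $G^\vee(\Lambda_0)$. Therefore $u(x)$ lies in the double coset of
\[
q^{-\rho}\dot wq^{\rho}=q^{-(\rho-w\rho)}\dot w .
\]
Now $\rho-w\rho=\rho+w_L\rho=2\rho-2\rho_L$, which is dominant. The remaining statements follow from Theorem \ref{t:main} and Corollary \ref{c:sets}.
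\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lag}]
If the closed--open map does not kill the idempotent $e_x$, then $N$ is heavy for $\zeta_x$; see \cite{FOOO1}, or \cite{LZ} in the monotone setting. So $N$ meets the superheavy set $\mu^{-1}(\cO_{\xi(x)})$. The closed--open map is unital and $HF^*(N,N)\ne0$, so at least one such $x$ exists.
\end{proof}

We finish with three illustrations. In the first two, $G=SU(2)$. Then $Z$ is the additive group with coordinate $s_1$, and
\begin{equation}\label{e:su2}
\xi(x)=\max\big(\nu(z),0\big)\cdot2\rho,\qquad z=x(\Phi(s_1)).
\end{equation}

\medskip
\emph{Projective spaces:} Let $M=\mathbb{P}(V)$, where $V$ is a non-trivial unitary representation of $SU(2)$ of dimension $n$. Theorem \ref{t:monotone}, applied to the maximal torus of $SU(n)$, shows that the Clifford torus is superheavy for every $x$.

Take first $V=\C^2\oplus\C^{n-2}$, with the trivial action on the second summand. The zero level is $\mathbb{P}(\C^{n-2})$, which misses the Clifford torus. Hence $z\ne0$ at every point. For general $V$, the class $\Phi(s_1)$ gets multiplied by the degree of $\pi_3(SU(2))\to\pi_3(SU(n))$. This is the Dynkin index of $V$, which is positive. So for every $V$, the level $\mu^{-1}(\cO_{2\rho})$ is superheavy for $\zeta$, and $\mu^{-1}(0)$ is not heavy with complex coefficients.

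\medskip
\emph{Products:} Let $M_1$ and $M_2$ be monotone $SU(2)$-manifolds on which $\Phi(s_1)$ is not nilpotent. Choose points at which it takes values $z_1,z_2\in\C^\times q^{-1}$. For $\theta\in\Lambda_0^\times$, the $B$-field $A\mapsto\theta^{c_1^G(A)}$ on $M_2$ replaces $q$ by $\theta q$, and hence $z_2$ by $z_2/\theta$.

Given $0\le\tau<1$, we can choose $\theta$ so that $z_1+z_2/\theta=q^{-\tau}$. By \eqref{e:kunneth} and \eqref{e:su2}, the level $\mu^{-1}(\cO_{2\tau\rho})$ of the diagonal action on $M_1\times M_2$ is superheavy for this $B$-field. So there is a whole interval of pairwise disjoint non-displaceable levels. For $S^2\times S^2$, compare the interval of tori found in \cite{FOOO2}.

\medskip
\emph{Quadrics:} Let $G$ be simply connected, and let $c_1(M)$ be divisible by $m$. Then $QH^{ev}(M)|_{q=1}$ is graded by $\Z/m$, using complex degrees. The class $\Phi(s_j)$ has degree $-(d_j-1)/2$, and the numbers $(d_j-1)/2$ are the exponents of $G$. Suppose that $m$ divides no exponent, and that $x_0$ vanishes in all degrees other than $0\in\Z/m$. Then $u_0(x)=1$, so $\mu^{-1}(0)$ is superheavy for $\zeta_x$.

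A quadric of odd complex dimension $m\ge3$ has quantum cohomology $\C[h]/(h^{m+1}-4h)$. The point $h=0$ is of the kind just described, and it is the point seen by the standard Lagrangian sphere. So for any Hamiltonian action, linear or not, of a group with no exponent divisible by $m$, the zero level meets every Hamiltonian image of that sphere. The condition on exponents cannot be dropped. The group $Spin(m+2)$ has exponent $m$, and it acts transitively with empty zero level.

\end{document}
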